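\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm}

\newcommand\bC{{\mathbb C}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\bH{{\mathbb H}}
\newcommand\bV{{\mathbb V}}
\newcommand\fg{{\mathfrak g}}
\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cK{{\mathcal K}}
\newcommand\cN{{\mathcal N}}
\newcommand\cP{{\mathcal P}}
\newcommand\cV{{\mathcal V}}
\newcommand\sL{{\mathsf L}}
\newcommand\Gv{{\check G}}
\newcommand\om{{\omega}}
\newcommand\la{{\lambda}}
\newcommand\wti[1]{{\widetilde{#1}}}
\newcommand\Gr{{\mathrm{Gr}}}
\newcommand\IC{{\mathrm{IC}}}
\newcommand\Spr{{\mathrm{Spr}}}
\newcommand\St{{\mathrm{St}}}
\newcommand\MF{{\mathsf{MF}}}
\newcommand\Db{{\mathrm D^b}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Rep{Rep}
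\DeclareMathOperator\Pol{Pol}
\DeclareMathOperator\Perv{Perv}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\ch{ch}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title[Modular spin representations]{Modular spin representations and a geometric Satake equivalence for $Q(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We realize the representations of the queer supergroup $Q(n)$, in every characteristic other than $2$, as perverse matrix factorizations of a characteristic class on the affine Grassmannian. On the nilpotent cone, the same construction gives a Springer correspondence for the modular spin representations of symmetric groups, and expresses their decomposition numbers in terms of stalks.
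\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p\ge 0$, $p\ne2$, and let $\wti S_d$ be the pin double cover of the symmetric group. Up to Clifford theory, the spin representations of $\wti S_d$ over $k$ are the supermodules of the Sergeev superalgebra $Y_d=C_d\rtimes S_d$. Here $C_d$ is generated by odd anticommuting elements $\gamma_1,\dots,\gamma_d$ of square $1$. These supermodules are related to the queer supergroup $Q(n)$ as linear representations of $S_d$ are related to $GL_n$ (\cite{Se,BK1}). The irreducible ones were classified by Schur for $p=0$ and by Brundan and Kleshchev for $p>0$. In the second case even their dimensions are unknown in general.

For $p=0$, Ciubotaru \cite{Ci} discovered that the spin representations of a Weyl group are organized by the nilpotent orbits with solvable centralizer. A uniform proof was later given in \cite{CH}; see also \cite{BCT}. The question of a geometric construction was left open in \cite{Ci}. For linear representations, geometry is available in every characteristic, through Juteau's modular Springer correspondence \cite{Ju}, Mautner's realization of the Schur algebra \cite{Mau}, and the geometric Satake equivalence \cite{MV}. We prove spin counterparts of these three theorems in type $A$. Among the classical types this is the essential case, since in types $B$ and $D$ the spin representations are built from linear representations of $S_d$ (see \cite{Ci}).

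The construction depends on a single characteristic class. Let $X$ be either the nilpotent cone $\cN_d\subset\mathfrak{gl}_d(\bC)$ or the affine Grassmannian $\Gr_n$ of $GL_n$, with the usual action of a group $G$. Each carries a tautological equivariant virtual bundle $\cV$ (\S\ref{s:spaces}), and we set
\begin{equation}\label{e:omega}
\om=c_1(\cV)^2-2c_2(\cV)\in H^4_G(X,k).
\end{equation}
A \emph{factorization} is a $\bZ/2$-graded equivariant parity complex $\cE$ together with an odd morphism
\begin{equation}
D:\cE\to\cE[2]\quad\text{such that}\quad D^2=\om .
\end{equation}
Factorizations form a triangulated category $\MF(X)$. The stalks and costalks of a factorization are complexes, and the usual support conditions on them define a subcategory $\Perv(X,\om)$ (\S\ref{s:perv}). The basic example is the Springer sheaf equipped with a Dirac operator:
\begin{equation}\label{e:K}
\cK=\Big(\Spr\otimes C_d,\ \sum_{j=1}^d y_j\otimes\gamma_j\Big),
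\end{equation}
where $y_1,\dots,y_d$ are the Chern roots of $\cV$ on the Springer resolution.

The statements require some notation. A partition or dominant weight $\la$ is \emph{$p$-strict} if $\la_i=\la_{i+1}$ implies that $\la_i=0$ in $k$. Let $r(\la)$ be the number of $i$ with $\la_i\ne0$ in $k$. A $p$-strict partition is \emph{restricted} if $p=0$, or if $\la_i-\la_{i+1}\le p$ for all $i$, with strict inequality when $p\mid\la_i$. We write $P_\mu(z;q)$ for the Hall--Littlewood polynomial, and $\chi_\mu(\cF)$ for the Euler characteristic of the stalk of $\cF$ on the orbit labelled by $\mu$.

\begin{theorem}\label{t:satake}
There is an equivalence of monoidal triangulated categories
\begin{equation}
\Phi:(\MF(\Gr_n),*)\longrightarrow(\Db(\Rep Q(n)),\otimes)
\end{equation}
with the following properties.
\begin{enumerate}
\item It restricts to an equivalence $\Perv(\Gr_n,\om)\simeq\Rep Q(n)$.
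\item The orbit labelled by $\la$ carries a nonzero factorization if and only if $\la$ is $p$-strict. It then determines a simple perverse factorization $\IC_\la$, unique up to parity change, and $\Phi(\IC_\la)$ is the irreducible module $L(\la)$ of highest weight $\la$.
\item We have
\begin{equation}\label{e:char}
\ch L(\la)=\sum_{\mu\le\la,\ \mu\ p\text{-strict}}\chi_\mu(\IC_\la)\,P_\mu(z;-1).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:springer}
For $n\ge d$, the category $\Perv(\cN_d,\om)$ is equivalent to the category of polynomial representations of $Q(n)$ of degree $d$. Its simple objects $\IC_\la$ are indexed, up to parity change, by the $p$-strict partitions of $d$. Moreover:
\begin{enumerate}
\item The object $\cK$ is projective, and its endomorphism superalgebra is $Y_d$.
\item The $Y_d$-supermodule $\sigma_\la=\underline\Hom(\cK,\IC_\la)$ is nonzero if and only if $\la$ is restricted. The nonzero $\sigma_\la$ list the irreducible supermodules, up to parity change, without repetition.
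\item Let $p>0$, and let $\chi$ be the triangular matrix $(\chi_\mu(\IC_\la))_{\la,\mu}$. Let $\sigma^0_\xi$ be the irreducible supermodule in characteristic zero attached to a partition $\xi$ with $\ell(\xi)$ parts, all distinct. The multiplicity of $\sigma_\la$ in a reduction of $\sigma^0_\xi$ modulo $p$ is
\begin{equation}\label{e:dec}
2^{\lceil\ell(\xi)/2\rceil}\,(\chi^{-1})_{\xi,\la}.
\end{equation}
\end{enumerate}
\end{theorem}

When $p=0$, Theorem \ref{t:satake} implies that a representation of $Q(n)$ is the same thing as a $\bZ/2$-graded equivariant perverse sheaf on $\Gr_n$ with an odd square root of $\om$. The labels in both theorems have a simple origin. An orbit carries a factorization exactly when the restriction of $\om$ to it is a quadratic form in classes of degree two. For $p=0$ this says that the nilpotent element has a solvable centralizer, which is the condition in \cite{Ci}. For $p>0$ it is the condition of Brundan and Kleshchev.

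The Satake equivalences for supergroups that we know of concern the general linear and orthosymplectic families in characteristic zero, in degenerate or quantum form (\cite{BFGT,BFT1,BFT2}). We know of none for $Q(n)$. Several ingredients are borrowed. The gluing of homotopy categories of parity complexes is due to Achar and Riche \cite{AR}, and curved complexes of parity sheaves appear in \cite{AMRW}. Linear matrix factorizations and curved Koszul duality come from \cite{BEH,Po}, and Dirac operators are viewed as matrix factorizations in \cite{FT}. Proposition \ref{p:parity} is a form of the derived Satake equivalence, and its proof follows the method of \cite{Gi,BF,YZ,MR}. We use the classification results of \cite{BK1,BK2}. The polynomials $P_\mu(z;-1)$ already occur in \cite{Br} as Euler characters for $Q(n)$.

The results have two limitations. As with Juteau's theorem for linear representations, (\ref{e:dec}) turns decomposition numbers into local invariants of singularities, but gives no combinatorial rule for them. Also, we do not treat the modular spin representations of the other Weyl groups.

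\section{Preliminaries}

\subsection{The supergroup $Q(n)$}\label{s:Q}
Set $V=k^n$, $\Gv=GL(V)$ and $\fg=\End(V)$. Let $\overline Q$ be the monoid of supermatrices $\left(\begin{smallmatrix}a&\xi\\-\xi&a\end{smallmatrix}\right)$, where $a$ and $\xi$ are $n\times n$ matrices with even and odd entries respectively. Let $Q=Q(n)$ be its group of units. Thus
$$k[\overline Q]=k[a_{ij}]\otimes{\textstyle\bigwedge}(\xi_{ij}),\qquad k[Q]=k[\overline Q][\det(a)^{-1}].$$
The even subgroup of $Q$ is $\Gv$. The odd part of its Lie superalgebra is a copy of $\fg$, with bracket $xy+yx$. By \cite{Ma,BK2}, a $Q$-module is therefore a $\bZ/2$-graded rational $\Gv$-module $M$ with an equivariant linear map $\theta$ from $\fg$ to the odd endomorphisms of $M$, such that
\begin{equation}\label{e:theta}
\theta(x)^2=x^2\quad\text{on }M.
\end{equation}
Here the matrix $x^2\in\operatorname{Lie}\Gv$ acts by the derivative of the action of $\Gv$. The natural module is $\bV=V\otimes C_1$, with $\theta(x)=x\otimes\gamma_1$.

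We write $\Rep Q$ for the category of finite dimensional modules and even morphisms, and $\Pi$ for parity change. We put $\underline\Hom(M,N)=\Hom(M,N)\oplus\Hom(M,\Pi N)$. Multiplicities count $M$ and $\Pi M$ together. By \cite{BK2}, the simple modules are, up to $\Pi$, the $L(\la)$ for $p$-strict dominant $\la\in\bZ^n$. All weights of $L(\la)$ are $\le\la$, and
\begin{equation}\label{e:hw}
\dim L(\la)_\la=2^{\lceil r(\la)/2\rceil}.
\end{equation}

For tilting $\Gv$-modules we refer to \cite{Ja}. They are closed under tensor products, and $T(\la)$ denotes the indecomposable one of highest weight $\la$. Since $\Sym^a\fg^*$ has a good filtration,
\begin{equation}\label{e:van}
\Ext^i_\Gv(T,T'\otimes\Sym^a\fg^*)=0\qquad(i>0,\ T,T'\text{ tilting}).
\end{equation}

\subsection{Polynomial representations}
Let $\Pol_d\subset\Rep Q$ consist of the modules whose matrix coefficients lie in the degree $d$ part $k[\overline Q]_d$.

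\begin{theorem}[\cite{Se,BK1}]\label{t:BK}
Assume $n\ge d$.
\begin{enumerate}
\item The module $\bV^{\otimes d}$ is projective in $\Pol_d$, its endomorphism superalgebra is $Y_d$, and $\underline\Hom(\bV^{\otimes d},M)$ is the $(1^d)$-weight space of $M\in\Pol_d$.
\item The simple objects of $\Pol_d$ are the $L(\la)$ for $p$-strict partitions $\la$ of $d$. The space $\underline\Hom(\bV^{\otimes d},L(\la))$ is nonzero exactly for restricted $\la$. These spaces list the simple $Y_d$-supermodules up to $\Pi$.
\item If $p=0$, then $\ch L(\xi)=2^{\lceil\ell(\xi)/2\rceil}P_\xi(z;-1)$ for every partition $\xi$ of $d$ with distinct parts.
\end{enumerate}
\end{theorem}

\subsection{The two spaces}\label{s:spaces}
Varieties are complex, and sheaves have coefficients in $k$. On $\cN_d$ we take $G=GL_d(\bC)$, and $\cV$ is the standard representation. The orbits are indexed by Jordan types.

The space $\Gr=\Gr_n$ consists of the lattices $\sL\subset\bC((t))^n$, and we take $G=GL_n(\bC[[t]])$. Put $\sL_0=\bC[[t]]^n$, and on any finite union of orbits put
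$$\cV=[\sL/t^N\sL_0]-[\sL_0/t^N\sL_0]\qquad(N\gg0).$$
The orbits are those of the lattices $\bigoplus_i t^{-\la_i}\bC[[t]]e_i$, for dominant $\la\in\bZ^n$.

In both cases, let $i_\la:X_\la\to X$ be the orbit labelled by $\la$, and let $m_a$ be the multiplicity of $a$ in $\la$. Here $a\ge1$ for $\cN_d$, and $a\in\bZ$ for $\Gr$. The stabilizer is connected, with reductive quotient $\prod_aGL_{m_a}$. On this group $\cV$ restricts to $\sum_a a\,[\bC^{m_a}]$. We halve degrees and write $R_\la^j=H_G^{2j}(X_\la)$. Then
\begin{equation}\label{e:R}
R_\la=k[c_{i,a}:1\le i\le m_a],\qquad \om|_{X_\la}=\sum_a a\,(c_{1,a}^2-2c_{2,a}),
\end{equation}
where $c_{i,a}=c_i(\bC^{m_a})$ has degree $i$.

On the convolution space of triples $(\sL_0,\sL_1,\sL_2)$, the class $\cV$ of the pair $(\sL_0,\sL_2)$ is the sum of those of $(\sL_0,\sL_1)$ and $(\sL_1,\sL_2)$. Hence the total Chern class $c_u=\sum_i u^ic_i(\cV)$ is multiplicative under convolution, while
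\begin{equation}\label{e:add}
\om_{\cE*\cE'}=\om_\cE*1+1*\om_{\cE'}.
\end{equation}

\subsection{Parity complexes}\label{s:parity}
Let $X$ be one of the two spaces, or a locally closed finite union of orbits in one of them. The parity of $\dim X_\la$ is constant on each connected component. Let $\cP(X)\subset \mathrm D^b_G(X)$ consist of the $\cE$ such that $i_\la^*\cE$ and $i_\la^!\cE$ have cohomology only in degrees congruent to $\dim X_\la$ modulo $2$, for all $\la$. We put
$$\Hom^j(\cE,\cE')=\Hom(\cE,\cE'[2j]).$$
The following facts are proved in \cite{JMW,JMW2}.

\begin{enumerate}
\item[(P1)] Equivariant cohomology identifies $\cP(X_\la)$ with graded free $R_\la$-modules of finite rank. We normalize it by $k[\dim X_\la]\mapsto R_\la$.
\item[(P2)] Let $i:Z\to X$ be a closed orbit, with open complement $j$. There is a natural exact sequence
$$0\to\Hom^\bullet(i^*\cE,i^!\cE')\to\Hom^\bullet(\cE,\cE')\to\Hom^\bullet(j^*\cE,j^*\cE')\to0.$$
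The first term equals $\Hom^\bullet(i_*i^*\cE,\cE')$, and the first map is composition with the unit $\cE\to i_*i^*\cE$.
\item[(P3)] The category $\cP(X)$ is Krull--Schmidt. Its indecomposables are the even shifts of perverse sheaves $\cE_\la$, where $\cE_\la$ is supported on $\overline{X_\la}$ and extends $k[\dim X_\la]$. Restriction to an open union of orbits is essentially surjective.
\end{enumerate}

On $\Gr$, call $\varpi_i=(1^i,0^{n-i})$, $1\le i\le n$, and $-\varpi_n$ the \emph{letters}. Their orbits are closed and smooth. To a word $w$ in the letters, attach the convolution product $\cE_w$ of the corresponding sheaves. Attach to it also the tensor product $T_w$ of the corresponding modules $\bigwedge^iV$ and $\det^{-1}$. Every dominant weight is the sum of the letters of some word.

\begin{enumerate}
\item[(P4)] If the letters of $w$ have sum $\la$, then $\cE_w$ is the direct sum of $\cE_\la$ and of sheaves $\cE_\mu$ with $\mu<\la$. Likewise, $T_w$ is the direct sum of $T(\la)$ and of modules $T(\mu)$ with $\mu<\la$. In particular, $\cP(\Gr)$ is closed under convolution.
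\end{enumerate}

\section{Perverse factorizations}\label{s:perv}

\subsection{Definitions}
Let $(\cE,D)$ and $(\cE',D')$ be factorizations, with $\cE,\cE'\in\cP(X)$. Since $\om$ commutes with all morphisms, $\Hom^\bullet(\cE,\cE')$ is a complex of super vector spaces under
$$f\mapsto D'f-(-1)^{|f|}fD,$$
where $|f|$ is the parity of $f$. Morphisms in $\MF(X)$ are the even classes in its $H^0$. The shift is $\Sigma(\cE,D)=(\Pi\cE[2],-D)$. With the usual mapping cones, $\MF(X)$ is triangulated.

By (\ref{e:add}), the category $\MF(\Gr)$ is monoidal under
$$(\cE,D)*(\cE',D')=(\cE*\cE',\,D*1+\epsilon*D'),$$
where $\epsilon$ is the parity operator of $\cE$.

The functors $i_\la^*$ and $i_\la^!$ act on factorizations. By (P1), an object $F$ of $\MF(X_\la)$ is a graded free $R_\la$-supermodule with an odd operator of degree $1$ and square $\om$. Its reduction $\overline F=F/R_\la^{>0}F$ is a complex. We say that $F$ lies in degrees $\le a$, or $\ge a$, if $H^\bullet(\overline F)$ does.

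\begin{definition}
We write $\cF\in\MF^{\le0}(X)$ if every $i_\la^*\cF$ lies in degrees $\le0$, and $\cF\in\MF^{\ge0}(X)$ if every $i_\la^!\cF$ lies in degrees $\ge0$. The intersection of these subcategories is $\Perv(X,\om)$. We put
$$\chi_\la(\cF)=\sum_j(-1)^j\dim H^j(\overline{i_\la^*\cF}),$$
where $\dim$ is the ordinary dimension.
\end{definition}

\subsection{A single orbit}

\begin{lemma}\label{l:orbit}
The conditions above define a bounded $t$-structure on $\MF(X_\la)$. If $\la$ is not $p$-strict, then $\MF(X_\la)=0$. If $\la$ is $p$-strict, the heart is the category of finite dimensional supermodules over the Clifford algebra of a quadratic form of rank $r(\la)$. Up to $\Pi$ it has one simple object $U_\la$, of dimension $2^{\lceil r(\la)/2\rceil}$.
\end{lemma}

\begin{proof}
Write $R=R_\la$. Suppose that $e\in F$ is homogeneous and $De\notin R^{>0}F$. Then $e,De$ are part of a basis. They span a subfactorization, which is contracted by the homotopy $De\mapsto e$, $e\mapsto0$. Dividing by such pieces, we see that every object is isomorphic to a \emph{minimal} one, meaning that $DF\subset R^{>0}F$. The generators of a minimal object are counted by $H^\bullet(\overline F)$.

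In a minimal object, $D$ sends a generator of degree $j$ to a combination of generators of degree $\le j$. So the generators of degree $\le0$ span a subfactorization, and this gives the truncation triangle. A module generated in degrees $\le0$ has no nonzero map of degree $0$ to a module generated in degrees $\ge1$. The axioms of a $t$-structure follow.

An object of the heart has the form $U\otimes R$, with $U$ in degree $0$ and $D\in\End(U)\otimes R^1$. There are no homotopies between such objects. If $\om\notin\Sym^2R^1$, the equation $D^2=\om$ forces $U=0$. Otherwise it says that $U$ is a supermodule over the Clifford algebra of the form $\om$ on $(R^1)^*$.

Since $p\neq2$, (\ref{e:R}) shows that $\om\in\Sym^2R^1$ exactly when $a=0$ in $k$ for every $a$ with $m_a\ge2$. This is $p$-strictness. The form is then $\sum_a a\,c_{1,a}^2$, which has rank $r(\la)$.
\end{proof}

\subsection{Gluing}

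\begin{proposition}\label{p:glue}
The pair $(\MF^{\le0}(X),\MF^{\ge0}(X))$ is a bounded $t$-structure, and its heart has finite length. Up to $\Pi$, the simple objects are the $\IC_\la$, for the $p$-strict labels $\la$ of orbits in $X$. The object $\IC_\la$ is the unique factorization on $\overline{X_\la}$ that restricts to $U_\la$ on $X_\la$ and such that, for $\mu<\la$, the object $i_\mu^*\IC_\la$ lies in degrees $<0$ and $i_\mu^!\IC_\la$ lies in degrees $>0$.
\end{proposition}

\begin{proof}
We may assume that there are finitely many orbits, and we use induction on their number. Let $i:Z\to X$ be a closed orbit, with complement $j$. The functors $i^*,i_*,i^!,j^*$ act on factorizations. The adjunctions $(i^*,i_*)$ and $(i_*,i^!)$ hold for the $\Hom$ complexes, and (P2) is an exact sequence of complexes.

We claim that every factorization on $X\setminus Z$ extends to $X$. By (P3) and (P2), we can extend its parity complex to some $\cE$, and its operator to an odd $D\in\Hom^1(\cE,\cE)$. Put $\cE'=i_*i^*\cE$ and $D'=i_*i^*D$, and let $\alpha:\cE\to\cE'$ be the unit. By (P2), there is a unique $\beta\in\Hom^2(\cE',\cE)$ such that
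$$D^2-\om=\beta\alpha.$$
We have $\alpha D=D'\alpha$. We also have
$$D\beta=\beta D',\qquad\alpha\beta=D'^2-\om,$$
because both identities hold after composition with $\alpha$, and this composition is injective by (P2). Therefore the odd operator
$$\begin{pmatrix}D&-\beta\\ \alpha&-D'\end{pmatrix}\quad\text{on}\quad\cE\oplus\Pi\cE'[-2]$$
has square $\om$. This proves the claim.

For $\cF\in\MF(X)$, complete the adjunction maps to triangles
$$\cF_!\to\cF\to i_*i^*\cF,\qquad i_*i^!\cF\to\cF\to\cF_*.$$
Then $i^*\cF_!=0=i^!\cF_*$. For all $\cG$, (P2) now gives
$$\Hom(\cF_!,\cG)=\Hom(j^*\cF,j^*\cG),\qquad\Hom(\cG,\cF_*)=\Hom(j^*\cG,j^*\cF).$$
Together with the claim, this shows that $j^*$ has fully faithful left and right adjoints. We are thus in the recollement situation of \cite[\S1.4]{BBD}. The proposition follows from Lemma \ref{l:orbit} and the results proved there on glued $t$-structures and intermediate extensions.
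\end{proof}

Iterating (P2), we obtain a finite filtration of the complex $\Hom^\bullet(\cF,\cG)$ with quotients
\begin{equation}\label{e:filt}
\Hom^\bullet(i_\la^*\cF,i_\la^!\cG).
\end{equation}
If $\cF$ and $\cG$ are perverse, minimal models show that these quotients have no cohomology in negative degrees.

\section{$Q(n)$-types}

This section proves Theorem \ref{t:satake}.

\subsection{Parity complexes and tilting modules}
For graded $\Gv$-modules $M=\bigoplus M^i$ and $N=\bigoplus N^i$ that are bounded below, put
\begin{equation}\label{e:hom}
\Hom^j(M,N)=\prod_{i}\bigoplus_{a\ge0}\Hom_\Gv(M^i,N^{i+j-a}\otimes\Sym^a\fg^*).
\end{equation}
We view elements of this space as equivariant polynomial maps from $\fg$ to linear operators. They are composed and tensored pointwise. Let $\om_M\in\Hom^2(M,M)$ send $x$ to the action of $x^2\in\operatorname{Lie}\Gv$. It is additive on tensor products. It commutes with every equivariant map $f$, because $x^2$ centralizes $x$ and hence commutes with $f(x)$.

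\begin{proposition}\label{p:parity}
There is a monoidal equivalence, preserving the spaces $\Hom^\bullet$, from $\cP(\Gr)$ to the category of finite dimensional graded tilting modules with morphisms (\ref{e:hom}). It sends $\cE_\la[-2i]$ to $T(\la)$ in degree $i$, and $\om$ to $\om$. The endomorphism $c_1(\cV)$ of $\cE_{\varpi_1}$ is sent to the map $x\mapsto x\in\End(V)$.
\end{proposition}

\begin{proof}
Let $A=k[x_1,\dots,x_n]^{S_n}$. We identify it both with $H_G^\bullet(\mathrm{pt})$ and with $k[\fg]^\Gv$. In this proof $\deg x_i=2$. Identify $V\otimes A$ with $A[y]/\prod_i(y-x_i)$, giving the basis vector $y^j$ the degree $2j-n+1$. Multiplication by $y$ is the companion matrix $\kappa\in\fg\otimes A$. Put
$$g_u=1+u\kappa\in\Gv(A[[u]]).$$
We describe the morphisms between words, on both sides, as the $A$-linear maps that commute with $g_u$.

\smallskip
\emph{The algebraic side.} Let $J$ be the centralizer of $\kappa$. It is the unit group scheme of $A[\kappa]$, so it is smooth over $A$. Conjugating $\kappa$ makes $\Gv\times\operatorname{Spec}A$ a $J$-torsor over the set of matrices that have a cyclic vector. The complement of this set in $\fg$ has codimension at least $2$. Hence $f\mapsto f(\kappa)$ identifies $\Hom^\bullet(T,T')$ with the $J$-equivariant $A$-linear maps $T\otimes A\to T'\otimes A$. It doubles degrees.

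By flatness, $J$-equivariance can be tested over the field $k(x_1,\dots,x_n)$. There $J$ is a split maximal torus, and $g_u$ acts on the weight $\la$ by $\prod_i(1+ux_i)^{\la_i}$. These series are distinct for distinct $\la$. So $J$-equivariance is the same as commuting with $g_u$.

\smallskip
\emph{Cohomology of words.} Let $\bH=H^\bullet_G(\Gr,-)$. For $\cE\in\cP(\Gr)$, the long exact sequences of local cohomology break up by parity. Thus $\bH(\cE)$ has a filtration with quotients $H_G^\bullet(X_\la,i_\la^!\cE)$. These are free over $R_\la$, hence over $A$.

In equivariant $K$-theory we have $[\sL/t\sL]=[\sL_0/t\sL_0]$, so the two actions of $A$ that enter into convolution agree. The K\"unneth formula therefore makes $\bH$ a monoidal functor to graded $A$-modules (compare \cite{YZ}).

The orbit of $\varpi_i$ is a Grassmannian, and $\cV$ is its tautological bundle. Let $y_1,\dots,y_i$ be its Chern roots. Symmetric polynomials in them act on $\bigwedge^iV\otimes A$, with $y_s$ acting as $\kappa$ on the $s$-th factor. Over $k(x_1,\dots,x_n)$ they act by evaluation at the $i$-element subsets of $\{x_1,\dots,x_n\}$. So the action factors through the equivariant cohomology of the Grassmannian. The map
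$$f\mapsto f\cdot(y^{i-1}\wedge\dots\wedge y\wedge1)$$
sends the Schur polynomial $s_\nu$ to $y^{\nu_1+i-1}\wedge\dots\wedge y^{\nu_i}$, hence a basis to a basis (compare \cite{LT}). It is a graded isomorphism $\bH(\cE_{\varpi_i})\cong\bigwedge^iV\otimes A$. Under it, $c_u=\prod_s(1+uy_s)$ becomes $g_u$, and $\om=\sum_s y_s^2$ becomes the action of $\kappa^2\in\operatorname{Lie}\Gv$.

The same identifications hold for $-\varpi_n$, where the orbit is a point and $\cV=-[\bC^n]$. By \S\ref{s:spaces}, we get $\bH(\cE_w)\cong T_w\otimes A$ for every word $w$, with the same descriptions of $c_u$ and $\om$.

\smallskip
\emph{The geometric side.} We show that $\bH$ identifies $\Hom^\bullet(\cE_w,\cE_{w'})$ with the $A$-linear maps that commute with $c_u$. The sheaf $\cE_w$ has a dual for convolution (\cite{MV}), which is again a word. The functor $\bH$ preserves duals, and $c_u$ acts contragrediently on them because it is multiplicative. So we may assume that $\cE_w$ is the unit $\cE_0$.

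For a word $\cE$, the space $\Hom^\bullet(\cE_0,\cE)=H^\bullet_G(i_0^!\cE)$ is the first step of the filtration of $\bH(\cE)$ above, and $c_u$ acts on it as $1$. On the quotient labelled by $\la\ne0$, it acts as $\prod_i(1+ux_i)^{\la_i}\neq1$. This quotient is free over the domain $R_\la$, so it has no nonzero fixed vector. Hence the first step is exactly the set of vectors fixed by $c_u$, as required.

\smallskip
We have identified the two graded monoidal categories of words. Adjoining sums, shifts and summands gives the equivalence, by (P3) and (P4). Induction on $\la$, using (P4), shows that $\cE_\la$ corresponds to $T(\la)$.
\end{proof}

\subsection{Koszul duality}
Consider pairs $(M,D)$, where $M$ is a graded rational $\Gv$-supermodule, bounded below but possibly of infinite dimension, and $D\in\Hom^1(M,M)$ is odd with $D^2=\om_M$. They form a monoidal homotopy category $\cC$, defined as in \S\ref{s:perv}.

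Write $D=D_0+D_1+\cdots$ according to the polynomial degree $a$ in (\ref{e:hom}). Then
\begin{equation}\label{e:D0}
D_0^2=0,\qquad D_0D_1+D_1D_0=0.
\end{equation}
Call a pair \emph{acyclic} if the complex $(M,D_0)$ is. Acyclic pairs form a thick tensor ideal. Let $\cD$ be the Verdier quotient of $\cC$ by this ideal.

Proposition \ref{p:parity} gives a monoidal functor $\MF(\Gr)\to\cD$. On the other hand, by (\ref{e:theta}), a bounded below complex $(M^\bullet,\partial)$ of $Q$-modules gives the pair
$$\Big(\bigoplus_i\Pi^iM^i,\ \partial+(-1)^i\theta\Big).$$
This defines a triangulated functor $\Db(\Rep Q)\to\cD$. It is monoidal, with structure map $m\otimes m'\mapsto(-1)^{|m|i'}m\otimes m'$. Here $|m|$ is the original parity of $m$, and $i'$ is the degree of $m'$.

\begin{proposition}\label{p:koszul}
Both functors to $\cD$ are fully faithful. Every pair $(M,D)$ with $\dim M<\infty$ comes from an object of $\Db(\Rep Q)$. Up to the signs and parity changes above, the cohomology modules of that object are the $H^i(M,D_0)$, with $\theta$ induced by $D_1$.
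\end{proposition}

\begin{proof}
The filtration of $\Hom^\bullet(M,N)$ by polynomial degree is complete. Its quotients are shifts of the ordinary complexes
\begin{equation}\label{e:gr}
\Hom^\bullet_\Gv\big((M,D_0),\,(N,D_0)\otimes\Sym^a\fg^*\big).
\end{equation}
If all $N^i$ are injective over $\Gv$ and $M$ is acyclic, these complexes are acyclic, and so is $\Hom^\bullet(M,N)$. Hence morphisms into such an $N$ are the same in $\cC$ and in $\cD$.

Let $\mathfrak m\subset k[Q]$ be the ideal generated by the odd functions. Then $\mathfrak m^b/\mathfrak m^{b+1}=k[\Gv]\otimes\bigwedge^b\fg^*$. It follows that injective $Q$-modules are injective over $\Gv$. Fix an injective resolution $I$ of the trivial $Q$-module. For any $N$, the map $N\to N\otimes I$ is an isomorphism in $\cD$. So morphisms from $M$ to $N$ in $\cD$ are computed by $\Hom^\bullet(M,N\otimes I)$.

Suppose that $M$ and $N$ are finite dimensional and tilting. By (\ref{e:van}), the map $\Hom^\bullet(M,N)\to\Hom^\bullet(M,N\otimes I)$ is a quasi-isomorphism on each quotient (\ref{e:gr}). This proves that $\MF(\Gr)\to\cD$ is fully faithful.

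\smallskip
For the second functor, it suffices to compare $\Ext$ groups between modules $M,N\in\Rep Q$. The complex $N\otimes I$ is an injective resolution of $N$. So it is enough to show that, for an injective $Q$-module $E$, the cohomology of $\Hom^\bullet(M,E)$ is $\underline\Hom_Q(M,E)$, in degree $0$. The statement about $H^0$ is the definition of a $Q$-morphism.

For the higher cohomology, replace $E$ by the injective module $M^*\otimes E$ and $M$ by $k$. Then $E$ is a summand of a sum of copies of $k[Q]$ and $\Pi k[Q]$, so we may take $E=k[Q]$. The powers of $\mathfrak m$ filter $(k[Q]\otimes\Sym^a\fg^*)^\Gv$, with quotients $\bigwedge^b\fg^*\otimes\Sym^a\fg^*$. The odd invariant vector field $\theta(x)$ induces contraction with $x$ on the exterior factor. Thus, for the filtration by $a+b$, the associated graded differential is the Koszul differential
$${\textstyle\bigwedge^b}\fg^*\otimes\Sym^a\fg^*\longrightarrow{\textstyle\bigwedge^{b-1}}\fg^*\otimes\Sym^{a+1}\fg^*.$$
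In every characteristic, its only cohomology is at $a=b=0$. This proves the vanishing.

\smallskip
Finally, let $\dim M<\infty$. Put
$$\tau_iM=M^{<i}\oplus\ker(D_0|_{M^i}),\qquad\tau_i'M=M^{<i}\oplus D_0M^{i-1}.$$
Both are stable under $D$, by (\ref{e:D0}) and because $D_a$ lowers degrees for $a\ge2$. The inclusion $\tau_{i-1}M\subset\tau'_iM$ is an isomorphism in $\cD$. The quotient $\tau_iM/\tau_i'M=H^i(M,D_0)$ lies in a single degree. On it $D=D_1$, so it is a shifted $Q$-module. Short exact sequences of pairs give triangles in $\cD$. Hence $M$ is an iterated extension of these shifted modules, and the last two assertions follow.
\end{proof}

We obtain a fully faithful monoidal triangulated functor
$$\Phi:\MF(\Gr)\to\Db(\Rep Q),$$
which commutes with $\Pi$.

\subsection{The $t$-structure}

\begin{lemma}\label{l:embed}
Every $M\in\Rep Q$ is both a submodule and a quotient of some $N\in\Rep Q$ that is tilting as a $\Gv$-module.
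\end{lemma}

\begin{proof}
For $p=0$, take $N=M$. For $p>0$, let $\St$ be the Steinberg module of highest weight $(p^m-1)(n-1,\dots,1,0)$. It is both a Weyl module and a dual Weyl module. Fix a finite dimensional $\Gv$-module $E$. For $m\gg0$, the tensor identity and Kempf's vanishing theorem show that $E\otimes\St$ and its dual have good filtrations. So $E\otimes\St$ is tilting.

The $Q$-module $B=\operatorname{ind}_\Gv^Q\St$ has a $\Gv$-filtration with quotients $\St\otimes\bigwedge^b\fg^*$. Hence $N=M\otimes B\otimes B^*$ is tilting over $\Gv$ for $m\gg0$. Coevaluation and evaluation give $M\hookrightarrow N$ and $N\twoheadrightarrow M$.
\end{proof}

\begin{proposition}\label{p:exact}
The functor $\Phi$ is $t$-exact.
\end{proposition}

\begin{proof}
A module $N$ as in Lemma \ref{l:embed} equals $\Phi(\cG)$, where $\cG$ is the factorization $(N,\theta)$. The underlying complex of $\cG$ is a sum of unshifted perverse sheaves $\cE_\la$. Hence $\cG\in\Perv(\Gr,\om)$.

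Let $0\neq\cF\in\MF^{\le0}$, and let $H^a(\Phi\cF)$ be the top nonzero cohomology module. Embed it in such an $N$. This gives a nonzero morphism $\Phi\cF\to N[-a]$, hence a nonzero morphism $\cF\to\Sigma^{-a}\cG$. Therefore $a\le0$. For $\cF\in\MF^{\ge0}$, argue in the same way with a surjection onto the lowest cohomology module.
\end{proof}

\subsection{Characters}

\begin{lemma}\label{l:char}
For every $\cF\in\MF(\Gr)$,
$$\sum_i(-1)^i\ch H^i(\Phi\cF)=\sum_{\mu\ p\text{-strict}}\chi_\mu(\cF)P_\mu(z;-1).$$
\end{lemma}

\begin{proof}
Let $\cE$ be the perverse parity sheaf that corresponds to a tilting module $T$. We claim that
\begin{equation}\label{e:HL}
\ch T=\sum_{\mu,j}\dim\big(\overline{i_\mu^*\cE}\big)^{-j}\,q^j\,P_\mu(z;q).
\end{equation}
For $p=0$, this is Lusztig's theorem that the stalks of intersection complexes are given by Kostka--Foulkes polynomials (\cite{Lu1,Lu2}). For a word $\cE_w$, the stalks are the cohomology groups of the fibers of a proper map. They lie in degrees of one parity for every coefficient field, so their dimensions do not depend on $k$. Thus (\ref{e:HL}) holds for words. By (P4), it holds in general.

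Now put $q=-1$ and sum over the shifted summands of $\cF$. Passing to cohomology does not change the Euler characteristic on either side. The weights $\mu$ that are not $p$-strict contribute zero, by Lemma \ref{l:orbit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:satake}]
Let $\la$ be $p$-strict. By Proposition \ref{p:exact}, $M=\Phi(\IC_\la)$ is a module. By Lemmas \ref{l:char} and \ref{l:orbit}, its weights are $\le\la$, and $\dim M_\la=2^{\lceil r(\la)/2\rceil}$. By (\ref{e:hw}), $M$ has exactly one composition factor $L(\la)$, and all the others have smaller highest weights.

By induction on $\la$, the essential image of $\Phi$, which is a triangulated subcategory, contains every simple module. So $\Phi$ is an equivalence. Since it is $t$-exact, (1) follows. In particular, $M$ is simple. Together with Lemma \ref{l:orbit} and Proposition \ref{p:glue}, this gives (2). Part (3) is Lemma \ref{l:char}.
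\end{proof}

\begin{remark}
For $M=\Phi\cF$ and $N=\Phi\cG$, the filtration (\ref{e:filt}) gives a spectral sequence
$$\bigoplus_{\mu\ p\text{-strict}}H^\bullet\Hom^\bullet(i_\mu^*\cF,i_\mu^!\cG)\ \Longrightarrow\ \underline\Ext^\bullet_{Q(n)}(M,N).$$
In particular, the right hand side is finitely generated over $\underline\Ext^\bullet_{Q(n)}(k,k)$, which is the polynomial ring $R_0$.
\end{remark}

\section{$\wti S_d$-types}

We now prove Theorem \ref{t:springer}. Throughout, $n\ge d$ and $\cN=\cN_d$.

\subsection{From the nilpotent cone to the affine Grassmannian}\label{s:pi}
Let $\Gr^d\subset\Gr$ be the closed set of lattices $\sL\supset\sL_0$ with $\dim\sL/\sL_0=d$. Its orbits are indexed by the partitions of $d$. As in \cite{Lu1,Mau}, we compare it with $\cN$ through the nilpotent operator $t$ on $\sL/\sL_0$.

Let $Z\to\Gr^d$ be the $GL_d$-torsor of bases of $\sL/\sL_0$. A point of $Z$ consists of an element $e\in\cN$ and an embedding of $\bC[t]$-modules $(\bC^d,e)\to\bC((t))^n/\sL_0$. Every module map between these has the form
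$$v\mapsto\sum_{j\ge0}t^{-j-1}\phi(e^jv)$$
for a unique linear map $\phi:\bC^d\to\bC^n$. So $Z$ is open in $\cN\times\Hom(\bC^d,\bC^n)$, and $Z\to\cN$ is smooth. Pullback, descent and shift by $d(n-d)$ define a functor
$$\pi:\cP(\cN)\to\cP(\Gr^d).$$
It preserves $\om$, and it commutes with the functors $i_\la^*$ and $i_\la^!$. On the orbit $\la$ it is extension of scalars along
\begin{equation}\label{e:B}
R_\la^{\cN}\longrightarrow R_\la^{\Gr}=R^{\cN}_\la\otimes B_\la,\qquad B_\la=k[c_{i,0}:1\le i\le n-\ell(\la)].
\end{equation}
Consequently, $\pi$ induces a $t$-exact functor on factorizations that preserves every $\chi_\mu$. By Proposition \ref{p:glue}, it sends $\IC_\la$ to $\IC_\la$.

Chains of lattices $\sL_0\subset\sL_1\subset\dots\subset\sL_d=\sL$ with one dimensional steps are the same as $t$-stable complete flags in $\sL/\sL_0$. Hence $\pi\Spr=\cE_{\varpi_1}^{*d}$, and $y_j$ becomes $c_1(\cV)$ on the $j$-th factor. By Proposition \ref{p:parity},
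\begin{equation}\label{e:KV}
\Phi\pi(\cK)=\bV^{\otimes d}.
\end{equation}

\begin{lemma}\label{l:ff}
The functor $\pi$ is fully faithful on $\Perv(\cN,\om)$, and its image is closed under subquotients. It is also fully faithful on perverse parity sheaves and morphisms of degree $0$.
\end{lemma}

\begin{proof}
Let $\cF,\cG$ be perverse. The map $\Hom^\bullet(\cF,\cG)\to\Hom^\bullet(\pi\cF,\pi\cG)$ respects the filtrations (\ref{e:filt}). By (\ref{e:B}), it is injective, and its cokernel is filtered with quotients
$$\Hom^\bullet(i_\la^*\cF,i_\la^!\cG)\otimes B_\la^{>0}.$$
These have cohomology only in positive degrees. So the map is bijective on $H^0$. The same argument, with $D$ omitted, proves the last assertion.

Let $\cG'\subset\pi\cF$ be a nonzero subobject. All composition factors of $\pi\cF$ lie in the image of $\pi$. By fullness, a simple subobject of $\cG'$ comes from a subobject of $\cF$. Divide by it and use induction on the length. This shows that $\cG'$ and $\pi\cF/\cG'$ lie in the image.
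\end{proof}

\subsection{Polynomiality}
Having polynomial weights is not enough to make a $Q$-module polynomial. Let $E_{nn}\in\fg$ be the last diagonal matrix unit.

\begin{lemma}\label{l:crit}
Let $M\in\Rep Q$. Suppose that every weight $\mu$ of $M$ has $\mu_n\ge0$, and that $\theta(E_{nn})M_\mu=0$ whenever $\mu_n=0$. Then the matrix coefficients of $M$ lie in $k[\overline Q]$.
\end{lemma}

\begin{proof}
An element $(a,\xi)$ of the last diagonal factor $Q(1)$ acts on $M_\mu$ by
$$a^{\mu_n}\big(1\pm a^{-1}\xi\,\theta(E_{nn})\big).$$
By hypothesis, this extends regularly to $\overline Q(1)$.

Let $\delta$ be the upper left minor of size $n-1$ of the even matrix $a$. On the open set $\{\delta\ne0\}$ of $\overline Q$, there is a block Gauss decomposition
$$g=u^-\operatorname{diag}(g',g'')\,u^+.$$
Here $u^\pm\in Q$, $g'\in Q(n-1)$ and $g''\in\overline Q(1)$ are regular functions of $g$. So the matrix coefficients of $M$ lie in $k[\overline Q][\delta^{-1}]$, as well as in $k[\overline Q][\det(a)^{-1}]$. The polynomials $\delta$ and $\det(a)$ are coprime, and $k[\overline Q]$ is free over $k[a_{ij}]$. Hence the coefficients lie in $k[\overline Q]$.
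\end{proof}

\begin{proposition}\label{p:pol}
The functor $\Phi\pi$ is an equivalence from $\Perv(\cN,\om)$ to $\Pol_d$.
\end{proposition}

\begin{proof}
Every object of $\Pol_d$ embeds in a sum of copies of $k[\overline Q]_d$ and its parity change. These are quotients of sums of copies of $\bV^{\otimes d}$ and its parity change. By (\ref{e:KV}) and Lemma \ref{l:ff}, the functor is fully faithful and its image contains $\Pol_d$.

Conversely, let $\cF\in\Perv(\cN,\om)$, and let $(T,D)$ be the pair that corresponds to $\pi\cF$. The module $T$ is a sum of modules $T(\nu)$ for partitions $\nu$ of $d$, so its weights are nonnegative and have sum $d$. By Proposition \ref{p:koszul}, $\Phi\pi\cF=H^0(T,D_0)$, with $\theta$ induced by $D_1$. In view of Lemma \ref{l:crit}, it remains to prove the following statement. Let $T',T''$ be the tilting modules attached to two perverse parity sheaves on $\cN$, and let $f\in\Hom^1(T',T'')$ come from $\cN$. Then
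\begin{equation}\label{e:kill}
f(E_{nn})\,T'_\mu=0\quad\text{whenever }\mu_n=0.
\end{equation}

First take both sheaves to be $\Spr$. The space $\Hom^\bullet(\Spr,\Spr)$ is the equivariant Borel--Moore homology of the Steinberg variety (\cite{CG}). This variety is filtered by vector bundles of equal rank over the flag variety. So the space is generated over $k[y_1,\dots,y_d]$ by elements of degree $0$. Hence $f=\sum_jy_jw_j$, with $w_j\in\End_\Gv(V^{\otimes d})$. Each $w_j$ preserves weight spaces. The operator $y_j(E_{nn})$ is $E_{nn}$ on the $j$-th tensor factor, and it kills the weight spaces with $\mu_n=0$. This proves (\ref{e:kill}) in this case.

In general, each $T(\nu)$ is a summand of a tensor product of exterior powers of $V$. So it is both a quotient and a submodule of $V^{\otimes d}$. Choose a surjection $\alpha$ onto $T'$ from a sum of copies of $V^{\otimes d}$, and an injection $\beta$ of $T''$ into such a sum. Both maps come from $\cN$, by Lemma \ref{l:ff}. The first case applies to the entries of $\beta f\alpha$, and (\ref{e:kill}) follows for $f$.
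\end{proof}

\subsection{The correspondence}

\begin{proof}[Proof of Theorem \ref{t:springer}]
The equivalence is Proposition \ref{p:pol}, and the simple objects are described by Proposition \ref{p:glue}. The equivalence sends $\cK$ to $\bV^{\otimes d}$ and $\IC_\la$ to $L(\la)$. So (1) and (2) follow from Theorem \ref{t:BK}.

Since $\pi$ preserves the numbers $\chi_\mu$, formula (\ref{e:char}) holds with the stalks taken on $\cN$. The matrix $\chi$ is triangular, with diagonal entries $2^{\lceil r(\la)/2\rceil}$. A partition $\xi$ with distinct parts is $p$-strict, so inverting (\ref{e:char}) gives
$$P_\xi(z;-1)=\sum_\la(\chi^{-1})_{\xi,\la}\ch L(\la).$$
Consider a reduction modulo $p$ of the irreducible polynomial module of highest weight $\xi$ in characteristic zero (see \cite{BK1}). By Theorem \ref{t:BK}(3), its character is $2^{\lceil\ell(\xi)/2\rceil}P_\xi(z;-1)$. The characters of the $L(\la)$ are linearly independent, so the multiplicity of $L(\la)$ in it is (\ref{e:dec}). Taking the $(1^d)$-weight space is exact and commutes with reduction. This gives (3).
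\end{proof}

\begin{remark}
Let $p=d=3$. The $3$-strict partitions are $(3)$ and $(2,1)$, and only the second is restricted. In terms of monomial symmetric functions,
$$P_{(3)}(z;-1)=m_3+2m_{21}+4m_{111},\qquad P_{(2,1)}(z;-1)=m_{21}+2m_{111}.$$
The module $L(3)$ is the Frobenius twist of $V$. Its character is
$$m_3=P_{(3)}(z;-1)-2P_{(2,1)}(z;-1).$$
Hence $\chi=\left(\begin{smallmatrix}1&-2\\0&2\end{smallmatrix}\right)$. The stalk of $\IC_{(3)}$ on the subregular orbit has Euler characteristic $-2$, whereas for $p=0$ this number is $0$. Formula (\ref{e:dec}) says that the basic spin supermodule $\sigma^0_{(3)}$, of dimension $8$, reduces to two copies of $\sigma_{(2,1)}$, of dimension $4$.
\end{remark}

\end{document}
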